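# A universal lower bound for the tau constant of a metrized graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker and Rumely conjectured that the tau constant of a metrized graph is at least a universal multiple of its total length. We prove this conjecture with the constant $1/485$. The proof uses a periodic tiling of the space of flows by parallelepipeds indexed by spanning trees. The tile has small second moment, while the tiling property forces its projections to be spread out. We also construct planar graphs for which the ratio of tau constant to length tends to $239/47520<1/198$.

## 1. Introduction

A *metrized graph* $\Gamma$ is a finite connected graph in which each edge $e$ is an interval of length $\ell_e>0$. Regard length as electrical resistance, and write $r(x,y)$ for the effective resistance between two points. The *tau constant* is
$$\tau(\Gamma)=\frac14\int_\Gamma\Big(\frac{\partial}{\partial x}r(x,q)\Big)^2dx,$$
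which does not depend on the point $q$. This invariant arose in the work of Chinburg and Rumely [CR] on the reduction graphs of algebraic curves. It also plays a central part in Cinkir's proof of an effective Bogomolov conjecture over function fields [C3].

Let $\ell(\Gamma)$ be the total length. The ratio $\tau/\ell$ equals $1/4$ for a tree and $1/12$ for a circle. The basic question is whether it can be arbitrarily small.

**Conjecture 1.1** (Baker and Rumely [BR]). *There is a constant $C>0$ such that $\tau(\Gamma)\ge C\,\ell(\Gamma)$ for every metrized graph $\Gamma$.*

Cinkir [C1, C2] proved this for several classes of graphs. He obtained $C=1/108$ when all edges have equal length and all degrees are at least three, $C=1/108$ for 6-edge-connected graphs, and $C=1/300$ for 5-edge-connected graphs. He also reduced the conjecture to the 3-edge-connected case and proposed that $1/108$ works in general. The general lower bounds known to us tend to zero as the graph grows. Our main result removes this dependence.

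**Theorem 1.2.** *Every metrized graph satisfies $\tau(\Gamma)>\ell(\Gamma)/485$.*

The difficulty is that the edge lengths may occupy arbitrarily many scales. We handle this with an inequality for resistances. Let $\rho_e$ be the sum of $\ell_e$ and the resistance between the ends of $e$ in $\Gamma-e$. Throughout, we put
$$\kappa=2\pi\exp(1)=17.079\ldots$$

**Theorem 1.3.** *If $\Gamma$ is $k$-edge-connected with $k\ge3$, then*
$$\sum_e\rho_e\le\frac{k}{k-2}\cdot\frac{\kappa}{8}\,\big(\ell(\Gamma)-4\tau(\Gamma)\big).$$

We do not determine the best constant in Theorem 1.2, but the next result locates it within a factor of $2.5$.

**Theorem 1.4.** *There are planar metrized graphs $\Gamma_n$ with $\tau(\Gamma_n)/\ell(\Gamma_n)\to239/47520<1/198$.*

We claim no priority for the failure of $1/108$. We recall a report of examples with limiting ratio $59/7260\approx1/123$, although we cannot supply a reference.

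Our starting point is the method of McDonough [M]. He attaches a parallelepiped to each basis of a matrix and uses the orthogonality of circuits and cocircuits to show that lattice translates of these parallelepipeds do not overlap. A matrix-tree theorem then shows that they tile. We apply this argument to the lattice of integer flows of $\Gamma$.

The resulting tile is not new. It appears in [ABKS] and [JS], and the corresponding decomposition for regular matroids is used in [BBY]. De Jong and Shokrieh [JS] proved that its second moment is $\ell/8-\tau/2$, and we include a short proof of their formula.

The additional step is to use the tiling property in every dimension at once. Each coordinate projection of a uniform point of the tile has nonnegative entropy. Projecting in decreasing order of $\rho_e$ bounds a sum of the $\rho_e$ by the second moment, with no loss from the number of scales. For the full-dimensional projection, the entropy bound is classical in quantization theory (see [ZF]). Chains of lattice projections are used to bound covering radii in [DR, D].

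Section 2 fixes notation, and Section 3 collects facts about resistance. We construct the tiling in Section 4, compute its second moment in Section 5, and study its projections in Section 6. Section 7 proves Theorems 1.2 and 1.3, and Section 8 proves Theorem 1.4. Section 9 lists some open questions.

## 2. Notational Conventions

Graphs have at least one edge, and may have loops and parallel edges. We write $V$ and $E$ for the vertex and edge sets, and fix a vertex $q$. Each edge is oriented arbitrarily from $e^-$ to $e^+$. A graph is *$k$-edge-connected* if at least $k$ edges leave every nonempty proper subset of $V$.

For a function $\varphi$ on $V$, its slope and mean on $e$ are
$$D_e\varphi=\frac{\varphi(e^+)-\varphi(e^-)}{\ell_e},\qquad M_e\varphi=\frac{\varphi(e^+)+\varphi(e^-)}2 .$$
Integrals over a graph are taken with respect to length, and a prime denotes differentiation along edges. We abbreviate $\tau(\Gamma)$ and $\ell(\Gamma)$ to $\tau$ and $\ell$.

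## 3. Background and definitions

We refer to [LP] for standard facts about electrical networks. Let $j_p(x,y)$ be the potential at $y$ when a unit current enters at $x$ and leaves at the grounded point $p$. Then
$$2j_p(x,y)=r(x,p)+r(y,p)-r(x,y).$$
For $x\in V$ and any function $\varphi$ on $V$,
$$\sum_{f\in E}\ell_f\,D_f\varphi\;D_fj_q(x,\cdot)=\varphi(x)-\varphi(q).\tag{1}$$

Put $F_e=\ell_e/\rho_e$. For a bridge, $\rho_e=\infty$ and $F_e=0$. The parallel law gives $r(e^-,e^+)=\ell_e(1-F_e)$.

**Lemma 3.1.** *Let $K$ be a connected subgraph meeting the rest of $\Gamma$ only in terminals $t_1,\dots,t_m$. Let $h_i$ be the function on $K$ that is harmonic off the terminals, with $h_i(t_k)=\delta_{ik}$. Let $r_0(x)$ be the resistance in $K$ from $x$ to the set of terminals. If $p$ is a terminal or lies outside $K$, then for $x\in K$,*
$$r(x,p)=r_0(x)+\sum_ih_i(x)\,r(t_i,p)-\sum_{i<k}h_i(x)h_k(x)\,r(t_i,t_k).$$

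*Proof.* On $K$, subtract from $j_p(x,\cdot)$ the potential of a unit current entering at $x$ with all terminals grounded. The difference is harmonic off the terminals, so
$$r(x,p)=r_0(x)+\sum_ih_i(x)j_p(x,t_i).$$
By harmonicity again, $j_p(x,t_i)=\sum_kh_k(x)j_p(t_k,t_i)$. Now express $j_p(t_k,t_i)$ through resistances and use $\sum_ih_i=1$. $\square$

This gives a standard formula for $\tau$ (see [BR, C1]).

**Corollary 3.2.** *We have*
$$\tau=\sum_e\ell_e\Big(\frac{(D_er(\cdot,q))^2}{4}+\frac{F_e^2}{12}\Big)\ \ge\ \frac1{12}\sum_e\frac{\ell_e^3}{\rho_e^2}.$$

*Proof.* Apply Lemma 3.1 to a single edge $e$. At distance $t$ from $e^-$, the function $r(\cdot,q)$ is the linear interpolation of its end values plus $t(\ell_e-t)/\rho_e$. Its derivative is therefore $D_er(\cdot,q)+(\ell_e-2t)/\rho_e$. Square and integrate. $\square$

**Definition 3.3.** Give $\mathbb R^E$ the inner product $\langle a,b\rangle=\sum_e\ell_ea_eb_e$, with norm $|\cdot|$.

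- The *flow space* $H\subseteq\mathbb R^E$ consists of the vectors with zero divergence at every vertex. Its dimension is $g=|E|-|V|+1$.
- The *flow lattice* is $\Lambda=H\cap\mathbb Z^E$. We normalize volume on $H$ so that $H/\Lambda$ has volume $1$.
- The orthogonal projection onto $H$ is $\Pi$.
- The vector $v_e=\Pi(\mathbf 1_e)/\ell_e$ is the element of $H$ satisfying $\langle x,v_e\rangle=x_e$ for all $x\in H$.

The space $H^\perp$ consists of the vectors $D\varphi=(D_f\varphi)_{f\in E}$. Put $\psi_e(y)=D_ej_q(\cdot,y)$. By (1), the projection of $\mathbf 1_e/\ell_e$ onto $H^\perp$ is $D\psi_e$. Hence
$$\langle v_e,v_f\rangle=\frac{\delta_{ef}}{\ell_e}-D_f\psi_e,\qquad \ell_eD_e\psi_e=1-F_e,\qquad |v_e|^2=\frac1{\rho_e}.\tag{2}$$

If $T$ is a spanning tree, its fundamental cycles form a basis of $\Lambda$. The dual basis is $(v_e)_{e\notin T}$, so the coordinates outside $T$ identify $\Lambda$ with $\mathbb Z^g$.

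**Definition 3.4.** The *weight* of a spanning tree $T$ is
$$\operatorname{wt}(T)=Z^{-1}\prod_{e\notin T}\ell_e,$$
where $Z$ is chosen so that the weights sum to $1$.

By Kirchhoff's theorem, a random tree with these probabilities omits $e$ with probability $F_e$.

**Example 3.5.** Let $\Theta$ consist of two vertices joined by three edges of length $1$. The resistance between the vertices is $1/3$, and each edge has $\rho_e=3/2$ and $F_e=2/3$. Thus $\tau(\Theta)=3(\frac1{36}+\frac1{27})=\frac7{36}$.

## 4. A Tiling of the Flow Space

For a spanning tree $T$ and an edge $e\in T$, let $\sigma_T(e)=1$ if $e$ points toward $q$ in $T$, and let $\sigma_T(e)=-1$ otherwise. For $e\notin T$, put $\sigma_T(e)=0$.

**Definition 4.1.** Let
$$Q(T)=\big\{\xi\in[-\tfrac12,\tfrac12]^E:\ \xi_e=\sigma_T(e)/2\text{ for all }e\in T\big\}.$$
The *parallelepiped* of $T$ is $P(T)=\Pi(Q(T))$. The *tile* of $\Gamma$ is $\mathcal T=\bigcup_TP(T)$.

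**Lemma 4.2.** *The map $\Pi$ is injective on $Q(T)$, and $P(T)$ has volume $\operatorname{wt}(T)$.*

*Proof.* In the coordinates outside $T$, the linear part of $\Pi|_{Q(T)}$ has matrix $(\langle v_e,v_f\rangle\ell_f)_{e,f\notin T}$. The Gram matrix of $(v_e)_{e\notin T}$ is the inverse of the Gram matrix of the fundamental cycles.

The matrix whose rows are these cycles has maximal minors $\pm1$ on complements of spanning trees and $0$ elsewhere. By the Cauchy–Binet formula, their Gram determinant is $Z$. The determinant we need is therefore $Z^{-1}\prod_{f\notin T}\ell_f$. $\square$

The next proof adapts the sign argument of [M].

**Proposition 4.3.** *Let $z\in\Lambda$. If the interiors of $P(T)$ and $P(T')+z$ meet, then $z=0$ and $T=T'$.*

*Proof.* Suppose that $\Pi\xi=\Pi\xi'+z$, where $\xi$ and $\xi'$ lie in the relative interiors of $Q(T)$ and $Q(T')$. Then $\xi-\xi'-z\in H^\perp$, so
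$$\sum_e\ell_e\,z_e\,(\xi_e-\xi'_e-z_e)=0.$$
Every term is nonpositive, because $z_e$ is an integer and $|\xi_e-\xi_e'|\le1$. For $e\notin T$ we have $|\xi_e-\xi'_e|<1$, so the term vanishes only if $z_e=0$. Thus $z$ is a flow supported on a tree, and $z=0$.

Let $w_T\in\mathbb R^E$ carry one unit along $T$ from every other vertex to $q$. The sign of $w_T(e)$ is $\sigma_T(e)$. The divergence of $w_T$ does not depend on $T$, so $w_T-w_{T'}\in H$. Orthogonality now gives
$$\sum_e\ell_e(\xi_e-\xi'_e)\,w_T(e)+\sum_e\ell_e(\xi'_e-\xi_e)\,w_{T'}(e)=0.$$
Every term in both sums is nonnegative. Any $e\in T\setminus T'$ would contribute a positive term to the first sum. Hence $T=T'$. $\square$

**Corollary 4.4.** *The translates of $\mathcal T$ by $\Lambda$ cover $H$ and overlap only in sets of volume zero. Moreover, $|x|=\operatorname{dist}(x,\Lambda)$ for every $x\in\mathcal T$.*

*Proof.* By Lemma 4.2 and Proposition 4.3, the overlaps have volume zero, and the image of $\mathcal T$ in $H/\Lambda$ has volume $1$. This image is closed, so it is the whole torus. For $\xi\in Q(T)$ and $z\in\Lambda$,
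$$|\Pi\xi-z|^2-|\Pi\xi|^2=\sum_e\ell_e(z_e^2-2\xi_ez_e)\ge0.\qquad\square$$

## 5. The Second Moment of the Tile

**Definition 5.1.** The *moment* of $\Gamma$ is
$$I(\Gamma)=\int_{\mathcal T}|x|^2\,dx=\int_{H/\Lambda}\operatorname{dist}(x,\Lambda)^2\,dx.$$

The second expression shows that $I(\Gamma)$ depends only on the isometry class of $\Lambda$. For a tree it is zero.

**Proposition 5.2** (de Jong and Shokrieh [JS]). *We have $I(\Gamma)=\ell/8-\tau/2$.*

*Proof.* Choose $T$ with probability $\operatorname{wt}(T)$, and then choose $\xi$ uniformly in $Q(T)$. By Section 4, the point $\Pi\xi=\sum_e\ell_e\xi_ev_e$ is uniform in $\mathcal T$. We first find the moments of $\xi$ in terms of the matrix $N_{ef}=M_f\psi_e$.

Give each edge $e$ the weight $(1+s_e)/\ell_e$ in its forward direction and $(1-s_e)/\ell_e$ in its backward direction. This changes the bilinear form of the Laplacian, on functions vanishing at $q$, by
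$$(\chi,\varphi)\longmapsto-2\sum_es_e\,M_e\chi\,D_e\varphi.$$
The inverse of the unperturbed Laplacian is $j_q$. The directed matrix-tree theorem and the identity $\det(1+AB)=\det(1+BA)$ give
$$\mathbb E\prod_e\big(1+s_e\sigma_T(e)\big)=\det\big(1-2\operatorname{diag}(s)N\big).$$
Given $T$, the coordinates $\xi_e$ are independent with means $\sigma_T(e)/2$. Comparing coefficients yields
$$\mathbb E\xi_e=-N_{ee},\qquad \operatorname{Cov}(\xi_e,\xi_f)=-N_{ef}N_{fe}\quad(e\ne f).$$
Also, $\mathbb E\xi_e^2=(1-F_e)/4+F_e/12=1/4-F_e/6$.

By the symmetry of $j_q$, we have $N_{ee}=\frac12D_er(\cdot,q)$. Thus $\mathbb E\xi\in H^\perp$, and (2) gives
$$\begin{aligned}
I(\Gamma)&=\sum_{e,f}\ell_e\ell_f\langle v_e,v_f\rangle\operatorname{Cov}(\xi_e,\xi_f)\\
&=\sum_e\ell_e\Big(\frac{F_e}4-\frac{F_e^2}6-N_{ee}^2+\sum_f\ell_f\,D_f\psi_e\,M_f\psi_e\,N_{fe}\Big).
\end{aligned}$$
Here $D_f\psi_e\,M_f\psi_e=D_f(\psi_e^2/2)$, and $N_{fe}$ is the average of $D_fj_q(e^-,\cdot)$ and $D_fj_q(e^+,\cdot)$. Since $\psi_e(q)=0$, equation (1) evaluates the inner sum as
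$$\tfrac12M_e(\psi_e^2)=\tfrac12(M_e\psi_e)^2+\tfrac18(\ell_eD_e\psi_e)^2=\tfrac12N_{ee}^2+\tfrac18(1-F_e)^2.$$
Therefore
$$I(\Gamma)=\sum_e\ell_e\Big(\frac18-\frac{F_e^2}{24}-\frac{N_{ee}^2}2\Big),$$
which equals $\ell/8-\tau/2$ by Corollary 3.2. $\square$

**Example 5.3.** The tile of the graph $\Theta$ from Example 3.5 is a regular hexagon made of three rhombi. Its moment is $\frac38-\frac7{72}=\frac5{18}$.

## 6. Lower-Dimensional Projections

We now bound the moment from below, using only that $\mathcal T$ tiles.

For a random vector $Y$ with a bounded, compactly supported density $p$, let $\operatorname{Ent}(Y)=-\int p\log p$. We need three standard facts [CT, Chapter 8]:

- $\operatorname{Ent}(AY)=\operatorname{Ent}(Y)+\log|\det A|$ for an invertible matrix $A$.
- The entropy of a vector is at most the sum of the entropies of its coordinates.
- A real random variable satisfies $\operatorname{Ent}(Y)\le\frac12\log(\kappa\,\mathbb EY^2)$.

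**Proposition 6.1.** *For every spanning tree $T$,*
$$\sum_{e\notin T}\rho_e\le\kappa\,I(\Gamma).$$

*Proof.* No edge outside $T$ is a bridge. Label these edges $1,\dots,g$ so that $\rho_1\ge\dots\ge\rho_g$, and let $x$ be uniform in $\mathcal T$.

By Corollary 4.4, the vector $(x_1,\dots,x_g)$ is uniform modulo $\mathbb Z^g$. Hence $(x_1,\dots,x_m)$ is uniform modulo $\mathbb Z^m$ for each $m\le g$. Its density $p_m$ satisfies $\sum_{z\in\mathbb Z^m}p_m(\cdot+z)=1$ almost everywhere. In particular $p_m\le1$, so
$$\operatorname{Ent}(x_1,\dots,x_m)\ge0.$$

Apply the Gram–Schmidt process to $v_1,\dots,v_g$ to obtain an orthonormal basis $u_1,\dots,u_g$ of $H$. Put $a_i=\kappa\,\mathbb E\langle x,u_i\rangle^2$, so that $\sum_ia_i=\kappa I(\Gamma)$.

The vector $(x_1,\dots,x_m)$ is obtained from $(\langle x,u_1\rangle,\dots,\langle x,u_m\rangle)$ by a triangular matrix. By (2), its diagonal entries satisfy $0<\langle v_i,u_i\rangle\le|v_i|=\rho_i^{-1/2}$. The three facts above give
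$$S_m:=\sum_{i=1}^m\log\frac{a_i}{\rho_i}\ \ge\ 2\operatorname{Ent}(x_1,\dots,x_m)\ \ge\ 0.$$
Set $\rho_{g+1}=0$. Using $t-1\ge\log t$ and summing by parts, we obtain
$$\sum_{i=1}^g(a_i-\rho_i)\ge\sum_{i=1}^g\rho_i\log\frac{a_i}{\rho_i}=\sum_{m=1}^g(\rho_m-\rho_{m+1})S_m\ge0.\qquad\square$$

## 7. Proving the Lower Bound

To pass from the complement of a tree to all edges, we use a standard property of minimum spanning trees.

**Lemma 7.1.** *If $\Gamma$ is $k$-edge-connected with $k\ge3$, then some spanning tree $T$ satisfies*
$$\sum_{e\in T}\rho_e\le\frac2k\sum_{e\in E}\rho_e.$$

*Proof.* Build $T$ by Kruskal's algorithm, considering edges in increasing order of $\rho_e$. For $t>0$, let $S=\{e:\rho_e>t\}$, and let $c$ be the number of components of $(V,E\setminus S)$. Then $|T\cap S|=c-1$.

If $c\ge2$, at least $k$ edges of $S$ leave each component, so $|S|\ge kc/2$. Thus $|T\cap S|\le2|S|/k$ in all cases. Integrate over $t$. $\square$

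*Proof of Theorem 1.3.* For the tree in Lemma 7.1, Propositions 6.1 and 5.2 give
$$\Big(1-\frac2k\Big)\sum_e\rho_e\le\sum_{e\notin T}\rho_e\le\frac\kappa8(\ell-4\tau).\qquad\square$$

**Corollary 7.2.** *If $\Gamma$ is $k$-edge-connected with $k\ge3$, then $t=\tau/\ell$ satisfies*
$$t(1-4t)^2\ge\frac{16}{3\kappa^2}\Big(1-\frac2k\Big)^2.$$

*Proof.* Hölder's inequality and Corollary 3.2 give
$$\ell^3\le\Big(\sum_e\frac{\ell_e^3}{\rho_e^2}\Big)\Big(\sum_e\rho_e\Big)^2\le12\,\tau\,\Big(\sum_e\rho_e\Big)^2.$$
Now apply Theorem 1.3. $\square$

For $k=4$ and $k=5$, this gives $\tau>\ell/219$ and $\tau>\ell/152$ respectively. The case $k=3$ gives the main theorem, after Cinkir's reduction, which we recover from Proposition 5.2.

*Proof of Theorem 1.2.* First suppose that $\Gamma$ is 3-edge-connected. Corollary 7.2 gives
$$t(1-4t)^2\ge\frac{16}{27\kappa^2}>0.002031.$$
The left side is increasing on $[0,1/12]$ and is less than $0.002029$ at $t=1/485$. Hence $t>1/485$.

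For the general case we induct on $|E|$. Trees satisfy $\tau=\ell/4$, so assume that $\Gamma$ is not a tree. By Proposition 5.2, $\tau=\ell/4-2I(\Gamma)$, and $I(\Gamma)$ depends only on the flow lattice.

If $\Gamma$ has a bridge $e$, contract it. The flow lattice is unchanged, so $\ell$ decreases by $\ell_e$ and $\tau$ decreases by $\ell_e/4$. The bound for the contracted graph implies the bound for $\Gamma$.

If $\Gamma$ has no bridge and is not 3-edge-connected, it has a cut $\{e,f\}$. Every flow satisfies $x_e^2=x_f^2$. Contract $f$ and give $e$ the length $\ell_e+\ell_f$. Forgetting the coordinate $f$ is an isometry between the two flow lattices. Thus $\ell$ and $\tau$ are both unchanged, and the induction hypothesis applies. $\square$

## 8. Graphs with Small Tau Constant

Our examples have the same total length at each of many scales. A *tripod* is a star with three legs of equal length, whose leaves are called terminals.

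**Definition 8.1.** Let $\Gamma_0$ be the tripod with legs of length $1$. Given $\Gamma_n$ with terminals numbered $1,2,3$, take three copies $K_1,K_2,K_3$ of it. For each $i<k$, join terminal $k$ of $K_i$ to terminal $i$ of $K_k$ by an edge of length $4\cdot3^n$. The result is $\Gamma_{n+1}$. Its terminal $i$ is terminal $i$ of $K_i$, which we call the *outer* terminal of $K_i$.

These graphs are planar, and their symmetries permute the terminals arbitrarily. By induction,
$$\ell(\Gamma_n)=3^n(4n+3).\tag{3}$$

Seen from its terminals, $\Gamma_n$ is electrically equivalent to the tripod $Y_n$ with legs of length $y=3^n$. To check this inductively, replace each $K_i$ by $Y_n$. We obtain a circle of length $18y$ with three equally spaced legs of length $y$, which we call $W_n$. The star–triangle transformation turns $W_n$ into $Y_{n+1}$.

For points $p,p'$ of any metrized graph, let $w$ be the potential of a unit current from $p$ to $p'$, and define
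$$J(x)=\tfrac12\big(r(x,p)+r(x,p')-r(p,p')\big),\qquad A(p,p')=\int J\,(w')^2.$$

We use two results from [C1]. First, $\tau$ is additive when graphs are glued at one point. Second, if $e$ is not a bridge, then
$$\tau(\Gamma)=\tau(\Gamma-e)+\frac{\ell_e}{12}-\frac R6+\frac{A}{\ell_e+R},\tag{4}$$
where $R=r(e^-,e^+)$ and $A=A(e^-,e^+)$ are computed in $\Gamma-e$.

Write $\alpha_n9^n$ for the value of $A$ at two distinct terminals of $\Gamma_n$.

**Lemma 8.2.** *We have $3^{-(n+1)}\tau(\Gamma_{n+1})=3^{-n}\tau(\Gamma_n)+\alpha_n/18$.*

*Proof.* Deleting one of the three new edges leaves three copies of $\Gamma_n$ and two edges of length $4y$ in series. This graph has tau constant $3\tau(\Gamma_n)+2y$, and $R=14y$.

On each piece of a series connection, $J$ and $w'$ agree with the corresponding functions of that piece alone. On a segment, $J=0$. Hence $A=3\alpha_ny^2$, and (4) gives $\tau(\Gamma_{n+1})=3\tau(\Gamma_n)+\alpha_ny/6$. $\square$

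To find the limit of $\alpha_n$, we compare integrals on $\Gamma_n$ and $Y_n$. We identify a vector in $\mathbb R^3$ with its harmonic extension from the terminals to either graph. We write
$$\delta_n(\,\cdot\,)=\int_{\Gamma_n}(\,\cdot\,)-\int_{Y_n}(\,\cdot\,),\qquad [u,w]=\sum_{i\bmod3}u_i(w_{i+1}-w_{i+2}).$$

**Lemma 8.3.** *There are constants $\beta_n\to1/90$ such that, for all $u,w\in\mathbb R^3$,*
$$\delta_n\big(u(w')^2\big)=0,\qquad \delta_n\big(u^2(w')^2\big)=3^{-n}\beta_n[u,w]^2.$$

*Proof.* For harmonic $w$, the integral $\int\varphi'w'$ depends only on the terminal values of $\varphi$ and the terminal currents of $w$. These currents agree on $\Gamma_n$ and $Y_n$. The identity
$$u\,w^m(w')^2=\Big(\frac{u\,w^{m+1}}{m+1}\Big)'w'-\Big(\frac{w^{m+2}}{(m+1)(m+2)}\Big)'u'$$
therefore shows that $\delta_n(uw^m(w')^2)=0$ for $m=0,1$.

For fixed nonconstant $w$, it follows that the constants and $w$ lie in the kernel of the quadratic form $u\mapsto\delta_n(u^2(w')^2)$. This form is thus $b(w)[u,w]^2$ for some number $b(w)$. For each $u$, it is also a quadratic polynomial in $w$. The linear forms $[u,\cdot\,]$ have no common factor, so $b(w)$ is a constant $b_n$.

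To compute $b_{n+1}$, take $u=(6,-3,-3)$ and $w=(0,3,-3)$, so that $[u,w]=54$. Where the legs of $W_n$ meet its circle, these functions have values $(4,-2,-2)$ and $(0,2,-2)$. The integral of $u^2(w')^2$ over the circle is
$$\Big(\frac{32}3+\frac83+\frac83\Big)\frac1y=\frac{16}y.$$
Over the equivalent tripod with legs $2y$, it is $16/(3y)$. The integrals over $W_n$ and $Y_{n+1}$ therefore differ by $32/(3y)$.

On the terminals of $K_1$, the functions have values $(6,3,3)$ and $(0,\frac13,-\frac13)$, with bracket $2$. Restriction to $K_1$ is a linear map on $\mathbb R^3$ modulo constants, so it multiplies every bracket by $2/54=1/27$. By symmetry, the same holds for $K_2$ and $K_3$. Hence
$$b_{n+1}=\frac{32}{3y\cdot54^2}+\frac{3\,b_n}{27^2}.$$
For $\beta_n=3^nb_n$, this reads $\beta_{n+1}=\frac8{729}+\frac{\beta_n}{81}$. Thus $\beta_n\to1/90$. $\square$

**Lemma 8.4.** *We have $9\alpha_{n+1}=\frac83+\frac53\alpha_n-\beta_n$.*

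*Proof.* Send a unit current between two terminals of $\Gamma_{n+1}$. In $W_n$, it splits into currents $2/3$ and $1/3$ along arcs of lengths $6y$ and $12y$. At distance $t$ along an arc of length $s$, we have $J=t(s-t)/(18y)$. The legs contribute nothing to $A$, so its value for $W_n$ is
$$\frac49\cdot\frac{(6y)^3}{108y}+\frac19\cdot\frac{(12y)^3}{108y}=\frac83y^2.\tag{5}$$

Replacing a copy of $Y_n$ by $\Gamma_n$ does not change $J$ or the current outside that copy. It remains to compute $\delta_n(J(w')^2)$ on each copy. Number its terminals so that $t_1$ is the outer one, and let $c_1,c_2,c_3$ be the currents entering there.

Put $U=(0,y,-y)$. The resistances between these terminals in the whole graph can be read from $W_n$:
$$r(t_i,t_k)=2y-\frac{(U_i-U_k)^2}{18y}\qquad(i\ne k).$$
We also have $\sum_{i<k}h_ih_k(U_i-U_k)^2=\sum_ih_iU_i^2-U^2$. Lemma 3.1 now shows that, on the copy,
$$J=f+h-\frac{U^2}{18y},\qquad\text{where } f=r_0-2y\sum_{i<k}h_ih_k.$$
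Here $h$ is harmonic and has the same terminal values for $\Gamma_n$ and $Y_n$. By Lemma 8.3, it contributes nothing to $\delta_n$.

The quantity $\delta_n(f(w')^2)$ is a quadratic form on $\{c:\sum_ic_i=0\}$ that is invariant under permutations. It is therefore a multiple of $\sum_ic_i^2$.

To find the multiple, consider $\Gamma_n$ and $Y_n$ alone, with $c=(1,-1,0)$. On these graphs $J$ differs from $f$ by harmonic functions with the same terminal values, and $A=0$ for the tripod. Thus
$$\delta_n(f(w')^2)=\tfrac12\alpha_ny^2\sum_ic_i^2.$$

Finally, $w(t_i)=yc_i$ up to a common constant, so $[U,w]=-3y^2c_1$. Lemma 8.3 gives
$$\delta_n\big(J(w')^2\big)=\frac{y^2}2\Big(\alpha_n\sum_ic_i^2-\beta_nc_1^2\Big).$$
Up to sign and the order of the last two entries, $c=(1,-\frac23,-\frac13)$ on two copies and $c=(0,\frac13,-\frac13)$ on the third. The three corrections sum to $y^2(\frac53\alpha_n-\beta_n)$. Adding (5) gives $9\alpha_{n+1}y^2$, as required. $\square$

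*Proof of Theorem 1.4.* By Lemmas 8.3 and 8.4,
$$\alpha_n\longrightarrow\frac3{22}\Big(\frac83-\frac1{90}\Big)=\frac{239}{660}.$$
Lemma 8.2 and (3) then give
$$\frac{\tau(\Gamma_n)}{\ell(\Gamma_n)}\longrightarrow\frac1{72}\cdot\frac{239}{660}=\frac{239}{47520}.\qquad\square$$

## 9. Further Questions

Theorems 1.2 and 1.4 place the infimum of $\tau/\ell$ between $1/485$ and $239/47520$.

**Question 9.1.** What is this infimum? Is it the same for planar graphs?

The constant $\kappa$ enters through a comparison with the Gaussian distribution. The circle shows that the constant in Proposition 6.1 cannot be smaller than $12$.

**Question 9.2.** Does Proposition 6.1 hold with $12$ in place of $\kappa$? This would give $\tau>\ell/243$.
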